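\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Mh}{\widehat{\mathcal M}}
\newcommand{\LL}{\mathcal L}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hd}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\medskip\noindent{\em Proof.}\ }

\title[Partition functions of higher genus]{The monster module and the partition functions of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a unitary vertex operator algebra and let $Z_g$ be its partition function of genus $g$. It is shown that the $Z_g$ determine $V$, as predicted by Friedan and Shenker, and that the fixed subalgebra of $\Aut V$ is generated by the quadratic Casimir vectors. The monster module is determined by a single $Z_g$, even among nonunitary algebras. It is also shown that the modular, factorizing partition functions required of Witten's extremal theories of central charge $24k$ exist for every $k$ and in every genus.
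\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb V=\bigoplus_{h\ge0}\mathbb V_h$ be the vertex operator algebra of Frenkel, Lepowsky and Meurman \cite{FLM}, whose automorphism group is the monster $\mathbb M$. The multiplicities of an irreducible character $\chi$ in the spaces $\mathbb V_h$ are the coefficients of a modular function $t_\chi$, and Harada and Lang \cite{HL} found its invariance group. These functions belong to genus one, and they are computed from the action of the group. The graded dimension does not mention the group, but in general it does not determine a vertex operator algebra, as the two even unimodular lattices of rank $16$ show. We therefore pass to higher genus.

Every vertex operator algebra in this paper has the form $V=\bigoplus_{h\ge0}V_h$ with $V_0=\C\one$, and carries a nondegenerate invariant bilinear form with $(\one,\one)=1$. This form is unique and symmetric. We call $V$ {\em unitary} if it has a real form $V_\R$, containing $\one$ and the conformal vector $\omega$, on which the form is positive definite \cite{DL}. We call $V$ {\em holomorphic} if it is rational and $C_2$-cofinite and is its own only irreducible module. We write $Y(v,z)=\sum v_{(j)}z^{-j-1}$. In a sum $\sum_{v\in V_h}$, the vector $v$ runs over a basis and $v'$ is the corresponding member of the dual basis.

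\hd{Definition.} The {\em partition function of genus $g$} is
$$Z_g^V=\sum_{h_1,\dots,h_g}q_1^{h_1}\cdots q_g^{h_g}\sum_{v_i\in V_{h_i}}
\bigl(\one,\,Y(v_1,w_1)Y(v_1',z_1)\cdots Y(v_g,w_g)Y(v_g',z_g)\one\bigr).$$
The {\em Casimir vectors} are the vectors $\sum_{v\in V_h}v_{(j)}v'$, and $PV$ is the vertex subalgebra which they generate.

\medskip

This is the formal series attached to a sphere with $g$ handles. Putting $q_g=0$ gives $Z^V_{g-1}$.

\hd{Problem 1.} Do the series $Z_g^V$ determine $V$?

\medskip

If $V$ is holomorphic of central charge $c$, then $Z_g^V$ is the expansion of a section $F_g^V$ of $\lambda^{c/2}$, where $\lambda$ is the Hodge line bundle on the moduli stack $\Mb_g$ of stable curves. Such a $V$ is {\em extremal of level $k$} if $c=24k$ and $V$ agrees with its Virasoro subalgebra in the weights $h\le k$. The monster module is extremal of level $1$. For an extremal $V$, the expansion of $F_g^V$ at any node is prescribed, up to order $k$, by the sections of lower genus. We call a sequence of sections with this property an {\em extremal system}. The exact definition is in Section 4.

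\hd{Problem 2.} Is there an extremal system of every level $k$?

\medskip

We recall what is known about these problems.

\medskip

(1). Friedan and Shenker \cite{FS} proposed that a conformal field theory can be recovered from its partition functions. Problem 1 is the chiral form of this proposal.

(2). Gaberdiel and Volpato \cite{GV} showed that the partition functions determine the affine symmetry. Codogni and Shepherd-Barron \cite{CS} showed that theta series on Jacobians distinguish even unimodular lattices.

(3). The closest work on Problem 1 is that of Carpi and Codogni \cite{CC}. They treat partition functions as Teichm\"uller modular forms, study $PV$, and compare $P\mathbb V$ with $\mathbb V^{\mathbb M}$. Subject to further conjectures, they also connect the uniqueness of $\mathbb V$ among unitary algebras with the slopes of divisors on $\Mb_g$. Casimir vectors of $\mathbb V$ were used earlier by Matsuo \cite{Mat}.

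(4). Extremal algebras and their characters were introduced by H\"ohn \cite{Ho}. Witten \cite{Wi} proposed them as the duals of three-dimensional gravity, and proposed higher genus partition functions as a test of their existence.

(5). In genus two this test is passed for $k=2,3$ \cite{Wi,GY}, and in fact for all $k$ \cite{GKV}. Yin \cite{Yin} proposed a conjectural sum over handlebodies for higher genus.

\medskip

We answer Problem 1 for unitary algebras, and Problem 2 in general. A derivation of $V$ is understood to kill $\omega$, and it is {\em inner} if it equals $a_{(0)}$ for some $a\in V_1$.

\hd{Theorem A.} {\em Let $V$ be unitary.

{\rm(1)} If $W$ is unitary and $Z_g^W=Z_g^V$ for all $g$, then $W\cong V$.

{\rm(2)} Suppose that $V$ is strongly finitely generated and that all its derivations are inner. Then there is a $g_0$ such that every $W$ with $Z_{g_0}^W=Z_{g_0}^V$, unitary or not, is isomorphic to $V$.

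{\rm(3)} $PV=V^{\Aut V}$.}

\hd{Theorem B.} {\em An extremal system of level $k$ exists for every $k\ge1$. If $k\ge2$, every solution of the conditions up to a given genus extends to all genera.}

\medskip

By Theorem A, one partition function determines $\mathbb V$, and with it $\mathbb M$ and all the $t_\chi$. An example in Section 3 shows that Problem 1 has a negative answer if no hypothesis is imposed. Theorem B constructs partition functions only. It does not decide whether extremal algebras exist for $k\ge2$.

The proof of Theorem A rests on the invariant theory of orthogonal groups. The same tool was used for graph parameters by Szegedy, Schrijver and Regts \cite{Sz,Sc,Re}, and we borrow their point of view. The proof of Theorem B rests on the ampleness theorem of Cornalba and Harris \cite{CH}. The ample class $k(12\lambda-\delta)$ which lies behind it also occurs in the work of Maloney and Eberhardt on chiral gravity \cite{Mal,Eb}.

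\section{Contractions of structure constants}

For $u\in V_a$ we have the standard identities \cite{LL,DL}
$$(u_{(j)}v,w)=(v,u^*_{(j)}w),\qquad u^*_{(j)}=(-1)^a\sum_{i\ge0}\frac1{i!}(L_1^iu)_{(2a-j-i-2)},\eqno(2.1)$$
$$u_{(j)}v=\sum_{i\ge0}\frac{(-1)^{j+i+1}}{i!}L_{-1}^i(v_{(j+i)}u),\eqno(2.2)$$
$$L_1(u_{(j)}v)=(L_1u)_{(j)}v+u_{(j)}L_1v+(2a-j-2)u_{(j+1)}v.\eqno(2.3)$$
Moreover $L_{-1}u=u_{(-2)}\one$, the adjoint of $L_m$ is $L_{-m}$, and $L_1V_1=0$.

A {\em word of genus $g$} is an expression formed with the products $u_{(j)}v$ from the symbol $\one$ and the letters $x_1,x_1',\dots,x_g,x_g'$. Each letter occurs exactly once, and $x_i$ and $x_i'$ are given a common weight $h_i$. To obtain its {\em value} in $V$, put $x_i=v_i$ and $x_i'=v_i'$ and sum over $v_i\in V_{h_i}$. A word is {\em ordered} if it has the form
$$x_{1(j_1)}x'_{1(k_1)}\cdots x_{g(j_g)}x'_{g(k_g)}\one.$$
The values of the ordered words of weight zero are the coefficients of $Z_g^V$, multiplied by $\one$. We call a finite linear combination {\em universal} if its coefficients do not depend on $V$.

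\hd{Lemma 1.} {\em The value of a word of genus $g$ is a universal combination of values of ordered words of genus $g$. This remains true if the operator $L_1$ is allowed in the word.}

\pf We first remove $L_1$. By (2.3) it can be moved inwards until it stands on a letter. It can then be removed by the identity
$$\sum_{v\in V_h}L_1v\otimes v'=\sum_{v\in V_{h-1}}v\otimes v'_{(-2)}\one$$
or its mirror image. This step lowers $\sum h_i$, so the process terminates.

Call the letters $u_1,\dots,u_r$ and their weights $a_1,\dots,a_r$. The formula for the modes of an iterate expresses a word through monomials $u_{\pi1\,(j_1)}\cdots u_{\pi r\,(j_r)}\one$, where $\pi$ is a permutation. The sums are finite, with bounds depending only on the weights, because $V$ has no negative weights.

By locality,
$$\prod_{i<j}(z_i-z_j)^{a_i+a_j}\;Y(u_{\pi1},z_{\pi1})\cdots Y(u_{\pi r},z_{\pi r})\one$$
is independent of $\pi$. Hence it has no negative powers of any $z_i$, and its component of a given weight is a homogeneous polynomial. Taking $\pi=1$ shows that the coefficients of this polynomial are universal combinations of ordered monomials. Now divide by the product and expand in $|z_{\pi1}|>\dots>|z_{\pi r}|$. This shows that every monomial is a universal combination of those coefficients. \qed

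\hd{Lemma 2.} {\em The values of all words span $PV$.}

\pf They span a vertex subalgebra which contains the Casimir vectors. Conversely, by \cite[Proposition 4.5.7]{LL}, $v_{(j)}v'_{(k)}w$ is a finite combination of vectors $(v_{(i)}v')_{(l)}w$, with coefficients depending only on $j$, $k$ and the weights. Thus $\sum_{v\in V_h}v_{(j)}v'_{(k)}$ preserves $PV$. So the ordered words have their values in $PV$, and Lemma 1 applies. \qed

\medskip

Fix $N\ge0$, and let $E_N$ be the direct sum of the spaces of trilinear forms on $V_a\times V_b\times V_c$ for $a,b,c\le N$. The products of $V$ define a point $\mu^V_N\in E_N$ with components
$$\mu_{abc}(u,v,w)=(u_{(a+b-c-1)}v,\,w).$$

A {\em diagram} is a finite trivalent graph with a weight $h\le N$ on each edge and an ordering of the three half-edges at each vertex. Loops and multiple edges are allowed. A diagram is either closed or has one edge with a free end. Place the components of a point of $E_N$ at the vertices and contract along the edges with the bilinear form. This defines a polynomial map $E_N\to\C$, or $E_N\to V_h$ if there is a free end of weight $h$.

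\hd{Lemma 3.} {\em Let $\Gamma$ be a connected diagram with first Betti number $g$. If $\Gamma$ has a free end, then $\Gamma(\mu_N^V)\in PV$. If $\Gamma$ is closed, then $\Gamma(\mu_N^V)$ is a universal combination of coefficients of $Z_g^V$. Moreover $Z_1^V$ determines every $\dim V_h$.}

\pf Suppose that $\Gamma$ has a free end. Cut $g$ edges so as to leave a tree, and put the letters $x_i,x_i'$ at the two ends of the $i$-th cut. Direct the tree towards the free end.

Each vertex now represents the bilinear map obtained from $\mu_{abc}$ by taking one of its three arguments as the output. For the third argument this map is a product. For the second it is $(u,w)\mapsto u^*_{(j)}w$, by (2.1). For the first it is a universal combination of the maps $(v,w)\mapsto v^*_{(j+i)}L_1^iw$, by (2.2) and (2.1). Hence $\Gamma(\mu_N^V)$ is a universal combination of values of words of genus $g$ in which $L_1$ is allowed. Lemmas 1 and 2 give the first assertion.

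If $\Gamma$ is closed, insert a vertex of type $(0,h,h)$ in an edge of weight $h$, and leave the new edge of weight $0$ free. Since $\mu_{0hh}(\one,v,w)=(v,w)$, the new diagram has the value $\Gamma(\mu_N^V)\one$. By the argument above, this is a universal combination of values of ordered words of weight zero. Finally, one vertex of type $(0,h,h)$ with a loop has the value $(\dim V_h)\one$. \qed

\section{Reconstruction}

In this section $V$ is unitary. Put
$$K_N=\prod_{h\le N}O(V_{h,\R}),\qquad G_N=\prod_{h\le N}O(V_h),\qquad K=\prod_{h\ge0}O(V_{h,\R}).$$
The groups $K_N$ and $K$ are compact, and $G_N$ is the complexification of $K_N$. The point $\mu_N^V$ is real. We need the following classical results.

\hd{Theorem 4.} (Weyl \cite{We}, Birkes \cite{Bi}, Kempf \cite{Ke}) {\em

{\rm(1)} The closed diagrams span the ring of $G_N$-invariant polynomials on $E_N$, and this ring is finitely generated. The diagrams with a free end of weight $h$ span the equivariant polynomial maps $E_N\to V_h$.

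{\rm(2)} Two real points with the same invariants lie in one $K_N$-orbit.

{\rm(3)} The $G_N$-orbit of a real point $\mu$ is closed. If $\nu\in E_N$ has the same invariants as $\mu$, there are $\gamma\in G_N$ and an algebraic homomorphism $\rho:\C^\times\to G_N$ such that $\lim_{t\to0}\rho(t)\gamma\nu=\mu$.}

\medskip

The value of a diagram is the product of the values of its components. So, by Lemma 3, the partition functions determine all the invariants of $\mu_N^V$. For fixed $N$, one $Z_g$ of sufficiently large genus is enough.

\hd{Lemma 5.} {\em Let $\Phi:V\to W$ be an isomorphism of graded vertex algebras which is isometric in weight $2$. Then $\Phi$ preserves the conformal vector.}

\pf Put $u=\Phi\omega_V-\omega_W$. Since $\Phi$ is graded, $u_{(1)}=0$. Both terms of $u$ are orthogonal to $L_{-1}W_1$, so $L_1u=0$. By (2.2),
$$0=u_{(1)}\omega_W=2u-L_{-1}L_1u+\tfrac12L_{-1}^2L_2u=2u.\qquad\qed$$

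\hd{Lemma 6.} {\em Suppose that $V$ is strongly generated by its vectors of weights $1,\dots,d$, and let $N\ge2d$. Let $W$ have the same graded dimension as $V$. Then every graded isometry $\phi:V_{\le N}\to W_{\le N}$ which carries $\mu_N^V$ to $\mu_N^W$ extends to an isomorphism $V\to W$.}

\pf We have $\phi\one=\one$, since this is the only nonzero idempotent of weight $0$. In the product vertex algebra $V\times W$, consider the vectors $\tilde a=(a,\phi a)$, where $a$ is homogeneous of weight between $1$ and $d$. Let $U$ be the span of the vectors
$$\tilde a^1_{(j_1)}\cdots\tilde a^r_{(j_r)}(\one,\one)\eqno(3.1)$$
with all $j_i<0$. Then $U$ projects onto $V$, and $U_{\le N}$ is the graph of $\phi$.

We claim that (3.1) lies in $U$ for arbitrary $j_i$. Use induction on $p=\sum\operatorname{wt}a^i$. For $l\ge0$, the vector $\tilde a_{(l)}\tilde b$ has weight less than $\operatorname{wt}a+\operatorname{wt}b\le N$, so it lies in the graph of $\phi$ and hence in $U$. By the commutator and iterate formulas, interchanging two adjacent modes therefore changes (3.1) by terms with smaller $p$. A mode with $j_i\ge0$ can thus be moved to the right, where it kills the vacuum. This proves the claim. So $U$ is a vertex subalgebra.

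The space $J=\{v:(v,0)\in U\}$ is a graded ideal of $V$ with $J_0=0$. For $v\in J_h$ and $u\in V_h$ we get $(u,v)=(\one,u^*_{(-1)}v)=0$. Hence $J=0$, and $U$ embeds in $W$. Since $U$ also maps onto $V$ and $\dim V_h=\dim W_h$, both projections are isomorphisms. Now use Lemma 5. \qed

\hd{Theorem 7.} {\em If $W$ is unitary and $Z_g^W=Z_g^V$ for all $g$, then $W\cong V$.}

\pf By Lemma 3 we may identify the Euclidean spaces $W_{h,\R}$ and $V_{h,\R}$. Let $S_N$ be the set of elements of $K$ which carry $\mu_N^V$ to $\mu_N^W$. It is nonempty by Theorem 4(2). The sets $S_N$ are closed and decreasing, so they have a common element. This element is a graded isometry which preserves all products. By Lemma 5 it is an isomorphism of vertex operator algebras. \qed

\hd{Theorem 8.} {\em Suppose that $V$ is strongly finitely generated and that all its derivations are inner. There is a $g_0$ such that $Z^W_{g_0}=Z^V_{g_0}$ implies $W\cong V$, whether or not $W$ is unitary.}

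\pf Take $N$ as in Lemma 6. Choose finitely many connected closed diagrams which generate the invariants of $E_N$, and let $g_0\ge1$ bound their Betti numbers.

Suppose that $Z^W_{g_0}=Z^V_{g_0}$. Identify $W_h$ and $V_h$ as complex quadratic spaces. Then $\mu_N^W$ and $\mu_N^V$ have the same invariants. By Theorem 4(3), we may change the identification so that
$$\lim_{t\to0}\rho(t)\mu_N^W=\mu_N^V.$$
Let $V^i$ be the subspace of $V_{\le N}$ on which $\rho(t)=t^i$. The limit says that a product of $V^i$ and $V^j$, taken in $W$, lies in $\bigoplus_{l\ge i+j}V^l$, and that its component in $V^{i+j}$ is the product taken in $V$. Here and below we consider only products of weight at most $N$.

The group $\rho(\C^\times)$ fixes $\mu_N^V$, so by Lemma 6 it acts on $V$ by automorphisms. Its generator is a derivation. Hence there is an $a\in V_1$ such that $a_{(0)}=i$ on $V^i$. By (2.2) we have $a_{(0)}a=0$, that is, $a\in V^0$.

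Regard $a$ as an element of $W_1$, and let $D$ be its zero mode in $W$. This is a skew-adjoint derivation of $W$, and $(D-i)V^i\subset\bigoplus_{l>i}V^l$. So $D$ is diagonalizable on $W_{\le N}$. Its eigenspace $W^i$ lies in $\bigoplus_{l\ge i}V^l$, and taking the first component gives an isomorphism $\pi:W^i\to V^i$.

A product of $W^i$ and $W^j$ lies in $W^{i+j}$, so $\pi$ preserves products. For $u\in W^i$ and $v\in W^j$, both $(u,v)$ and $(\pi u,\pi v)$ vanish if $i+j\ne0$. If $i+j=0$ they are equal, because $V^l\perp V^m$ for $l+m>0$. Thus Lemma 6 applies to $\pi^{-1}$. \qed

\hd{Theorem 9.} {\em $PV=V^{\Aut V}$.}

\pf An automorphism preserves the bilinear form, so it fixes the Casimir vectors.

For the converse, let $H_N$ be the stabilizer of $\mu=\mu^V_N$ in $K$, and let $H=\bigcap H_N$. By Lemma 5, $H\subset\Aut V$. It is enough to show that a real vector $v\in V_h$ which is fixed by $H$ lies in $PV$.

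The images of the groups $H_N$ in $O(V_{h,\R})$ form a decreasing sequence of compact Lie groups. This sequence is eventually constant, and by compactness its limit is the image of $H$. So $H_N$ fixes $v$ for some $N\ge h$.

The rule $\gamma\mu\mapsto\gamma v$ now defines a continuous equivariant map on the compact orbit $K_N\mu$. Approximate it uniformly by polynomial maps $E_N\to V_h$, and average these over $K_N$. We find that $v$ is a limit of values at $\mu$ of equivariant polynomial maps. By Theorem 4(1) and Lemma 3, these values lie in the finite dimensional space $PV\cap V_h$. Hence so does $v$. \qed

\medskip

Theorems 7, 8 and 9 make up Theorem A. The monster module is unitary \cite{DL}. It is $C_2$-cofinite \cite{DLM}, hence strongly finitely generated. It has no nonzero derivation, since $\Aut\mathbb V=\mathbb M$ is finite. So we obtain:

\hd{Corollary 10.} {\em For some $g_0$, the monster module is the only vertex operator algebra with partition function $Z_{g_0}^{\mathbb V}$. The Casimir vectors generate $\mathbb V^{\mathbb M}$. In particular, for the trivial character $\chi_1$,
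$$t_{\chi_1}=\sum_{h\ge0}\dim(P\mathbb V)_h\,q^{h-1}.$$}

\hd{Example.} The Heisenberg algebra of rank $6$ has the same partition functions as a vertex operator algebra which is not isomorphic to it. So the hypothesis on derivations in Theorem 8 cannot be dropped.

\pf Let $\mathfrak g_t$ have the basis $e_i,f_i$ $(1\le i\le3)$, with the $f_i$ central and $[e_1,e_2]=tf_3$ cyclically. The hyperbolic form which pairs $e_i$ with $f_i$ is invariant. Let $W_t$ be the corresponding universal affine algebra of level one, with the Sugawara vector $\sum e_{i(-1)}f_i$. Then $W_0$ is the Heisenberg algebra.

In the monomial basis, the products and the Gram matrices of $W_t$ are polynomials in $t$. The substitution $e_i\mapsto re_i$, $f_i\mapsto r^{-1}f_i$ gives an isomorphism $W_{r^3}\to W_1$ of determinant one in each weight. Hence the Gram determinants are constant, and they are nonzero because they are so at $t=0$. The coefficients of $Z_g^{W_t}$ are therefore polynomials in $t$ which are constant for $t\ne0$. So $W_0$ and $W_1$ have the same partition functions. Their weight one Lie algebras are not isomorphic. \qed

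\section{Sewing}

For $2g-2+n>0$, let $\Mh_{g,n}$ be the moduli space of stable $n$-pointed curves with a formal coordinate at each marked point. Let $P$ be a marked point with coordinate $x$. Regluing the formal disc at $P$ along $-x^{m+1}\partial_x$ defines a vector field $\xi_m^P$ on $\Mh_{g,n}$, which is tangent to the boundary. The fields with $m\ge0$ generate the changes of coordinate, and $\xi_{-1}^P$ moves $P$. A function killed by all the $\xi_m^P$, for one point $P$, is constant, since the complement of $P$ in a smooth curve is affine.

Let $\Mh'$ be either $\Mh_{g-1,n+2}$ or a product $\Mh_{g_1,n_1+1}\times\Mh_{g_2,n_2+1}$ with $g_1+g_2=g$ and $n_1+n_2=n$. Call the two additional points $P,Q$ and their coordinates $x,y$. Joining them by the equation $xy=q$ defines a {\em sewing map}
$$s:\Mh'\times\operatorname{Spf}\C[[q]]\longrightarrow\Mh_{g,n}.$$
It commutes with the fields $\xi_m$ at the other $n$ points. On a product of moduli spaces, line bundles and sections are understood as exterior products.

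We use the following facts about conformal blocks. They are due in this generality to Damiolini, Gibney and Tarasca, and go back to \cite{BS,TUY}. See also \cite{CC}.

\hd{Theorem 11.} (\cite{DGT1,DGT2,DGT3}) {\em Let $A$ be holomorphic of central charge $c$.

{\rm(1)} The coinvariants of $A^{\otimes n}$ form a line bundle $\LL\cong\lambda^{c/2}$ on $\Mb_{g,n}$. Each $a\in A^{\otimes n}$ defines a section $\la a\ra^A$ of $\LL$ over $\Mh_{g,n}$. These data are compatible with permuting the points, and with forgetting a point at which $\one$ is inserted. In genus zero, $\la\one\otimes\dots\otimes\one\ra^A$ trivializes $\LL$, and the $\la a\ra^A$ are the usual correlation functions.

{\rm(2)} At each marked point $P$, the Virasoro algebra acts with central charge $c$ on the sections of $\LL$ over $\Mh_{g,n}$. The operator $L_m^P$ is of first order with symbol $\xi_m^P$, and $L_m^P\la a\ra^A=\la L_m^Pa\ra^A$. The actions at different points commute. They are induced by an action on $\LL$ of the logarithmic Atiyah algebra of $\lambda^{c/2}$ over $\Mb_{g,n}$.

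{\rm(3)} For each sewing map there is an isomorphism $\sigma:\LL[[q]]\to s^*\LL$ such that
$$s^*\la a\ra^A=\sigma\bigl(S\la a\ra^A\bigr),\qquad S\la a\ra^A:=\sum_{h\ge0}q^h\sum_{v\in A_h}\la a\otimes v\otimes v'\ra^A.$$}

We abbreviate $\one\otimes\dots\otimes\one$ to $\one$, and put $F_g^A=\la\one\ra^A$. This section is pulled back from $\Mb_g$. For $g=0,1$ we read $\Mb_g$ as $\Mb_{0,3}$ and $\Mb_{1,1}$.

By (3) at $q=0$, the section $F_g^A$ is nonzero at every curve all of whose components are rational. In particular it is generically nonzero on every boundary stratum. Two properties of $\sigma$ can therefore be checked on this one section, where they follow from (2) and (3). First, $\sigma$ commutes with the $L_m$ at the other $n$ points. Second, the isomorphisms $\sigma$ for two different nodes commute with each other.

\hd{Lemma 12.} {\em The vector fields
$$\xi_m^P-q^m\xi_{-m}^Q,\quad \xi_m^Q-q^m\xi_{-m}^P\quad(m\ge1),\qquad \xi_0^P-q\partial_q,\quad \xi_0^Q-q\partial_q\eqno(4.1)$$
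are tangent to the fibres of $s$. For any vertex operator algebra $U$, the operators obtained by writing $L$ for $\xi$ kill $\sum_hq^h\sum_{v\in U_h}v\otimes v'$.}

\pf The sewn curve is obtained by gluing the formal neck with ring $\C[[x,y]]$, where $q=xy$, to the complement of $P$ and $Q$. The derivation $x^m(x\partial_x-y\partial_y)$ of the neck fixes $q$. On the two ends it restricts to $x^{m+1}\partial_x$ and $-q^my^{1-m}\partial_y$. Regluing along this pair therefore does not change the curve. The same is true with $x$ and $y$ exchanged, and for a simultaneous rescaling of $q$ and one of the coordinates. The second assertion holds because $L_m$ and $L_{-m}$ are adjoint. \qed

\medskip

The next lemma shows that these structures depend only on $c$.

\hd{Lemma 13.} {\em Let $A$ and $W$ be holomorphic of the same central charge. Their line bundles can be identified compatibly with the forgetful maps, the operators $L_m$ and the isomorphisms $\sigma$. If then $F_g^W=F_g^A$ for some $g\ge2$, we have $Z_g^W=Z_g^A$.}

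\pf Choose identifications over the $\Mb_g$ and pull them back. The curves with only rational components form a connected proper locus, on which $F_g^W/F_g^A$ is a nonzero constant. Normalize this constant to be $1$.

The two actions of the Atiyah algebra differ by a logarithmic one-form on $\Mb_{g,n}$. For $g\ge1$ this form is zero, since logarithmic one-forms inject into $H^1(\mathcal M_{g,n},\C)=0$. For $g=0$ it is zero because both versions of each $L_{-1}^P$ kill $F_0^A=F_0^W$.

To compare $\sigma^W$ and $\sigma^A$, add marked points so that each factor of $\Mh'$ has one besides $P$ and $Q$. The function $\sigma^W/\sigma^A$ is killed by all the $\xi_m$ at these points, so it depends only on $q$. It equals
$$s^*(F_g^W/F_g^A)\cdot S\la\one\ra^A/S\la\one\ra^W,$$
so by Lemma 12 it is killed by $\xi_0^P-q\partial_q$. Hence it is constant, and it is $1$ by our normalization.

For the last assertion, sew $g$ pairs of points $w_i,z_i$ of the projective line, using the coordinates $z-w_i$ and $z-z_i$, and apply Theorem 11(3) repeatedly. \qed

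\medskip

From now on $c=24k$ and $A=\mathbb V^{\otimes k}$, so that $\LL\cong\lambda^{12k}$. Let $\Vir$ be the universal Virasoro vertex operator algebra of central charge $c$. Since $c>1$, its bilinear form is nondegenerate.

Let $F_g$ be a section of $\LL$ on $\Mb_g$ for each $g$, with $F_0=F_0^A$. The ratio $f_g=F_g/F_g^A$ is a rational function of the unpointed curve. Hence the pull-back of $F_g$ to $\Mh_{g,n}$ is killed by all $L_m^P$ with $m\ge-1$. By the universal property of $\Vir$, there is a unique map $u\mapsto\la u\ra$ from $\Vir^{\otimes n}$ to the sections of $\LL$ which commutes with all $L_m^P$ and satisfies $\la\one\ra=F_g$. The $\la u\ra$ are the correlation functions given by the Ward identities. They are regular on all of $\Mh_{g,n}$, including the boundary. Put
$$S\la u\ra=\sum_{h\ge0}q^h\sum_{v\in\Vir_h}\la u\otimes v\otimes v'\ra.$$

\hd{Definition.} The sequence $(F_g)$ is an {\em extremal system of level $k$} if, for every $g$,
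$$s^*\la u\ra\equiv\sigma\bigl(S\la u\ra\bigr)\pmod{q^{k+1}}\eqno(E_g)$$
holds for all $n$, all sewing maps into $\Mh_{g,n}$, and all $u\in\Vir^{\otimes n}$.

\medskip

In words, the only states of weight at most $k$ which pass through a node, separating or not, are the descendants of the vacuum. By Theorem 11 and Lemma 13, the sections $F_g^W$ of an extremal algebra $W$ form an extremal system.

\section{Extremal systems}

We construct the $F_g$ by induction on $g$. The sections of lower genus prescribe $F_g$ on a thickening of the boundary $\Delta$ of $\Mb_g$. We show that these prescriptions are consistent, and then that they extend to $\Mb_g$.

When $u=\one$, the coordinates at the other $n$ points play no role, and we omit them. Dividing by the identity of Theorem 11(3) turns $(E_g)$ into
$$s^*f_g\equiv R\pmod{q^{k+1}},\qquad R=S\la\one\ra\big/S\la\one\ra^A.\eqno(5.1)$$
It is enough to check this on a dense open subset of $\Mh'$.

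\hd{Lemma 14.} {\em Let $t=0$ be a local equation of the branch of the boundary of $\Mb_{g,n}$ which belongs to $s$. Modulo $q^{k+1}$, the section $\sigma(S\la\one\ra)$ is the pull-back of a unique section of $\LL$ on $\{t^{k+1}=0\}$.}

\pf We have $s^*t=q\cdot(\text{unit})$. Modulo $q$, the map $s$ is the bundle of formal coordinates at $P$ and $Q$ over the branch. Modulo $q^{k+1}$, both $s$ and our section depend locally on finite jets of these coordinates. By the local criterion for flatness, the resulting map to $\{t^{k+1}=0\}$ is smooth and surjective, and it has connected fibres. The fields (4.1) span its relative tangent sheaf, because they do so modulo $q$.

Let $\ell$ be a local generator of $\LL$, and write $\sigma(S\la\one\ra)=\varphi\cdot s^*\ell$. On a dense open set we have $\varphi=R\cdot s^*(F_g^A/\ell)$. By Lemma 12, both factors are killed by the fields (4.1). So the relative differential of $\varphi$ is zero, and $\varphi$ descends. \qed

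\hd{Lemma 15.} {\em Condition $(E_0)$ holds, and $(E_1)$ holds for exactly one $F_1$. For $g\ge2$, condition $(E_g)$ holds as soon as it holds for $n=0$.}

\pf Both sides of $(E_g)$ commute with the Virasoro operators at the $n$ marked points. So it suffices to take $u=\one$ and to verify (5.1), and we may assume that the curve to be sewn is smooth. By Lemma 14 we may choose the coordinates $x,y$ as we like.

Suppose that the node is separating and that $P$ lies on a component of genus zero. Let $C$ be the other component, and take for $x$ a global coordinate. The one-point function at $P$ is then $v\mapsto(\one,v)$. So only $h=0$ contributes to the numerator and denominator of $R$, and $R=f_g(C)$. The sewn family is the blow-up of the constant family $C$ at the point $Q$ of the special fibre. Hence $s^*f_g=f_g(C)$ too. This proves (5.1) in this case, and in particular it proves $(E_0)$.

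If $g=1$, there remains the case of the projective line with $x=z$ and $y=1/z$. The sewn family is the Tate curve, and
$$R=\sum_h(\dim\Vir_h)q^h\Big/\sum_h(\dim A_h)q^h.$$
Since $F_1^A$ does not vanish at the cusp, (5.1) prescribes the coefficients of $q^0,\dots,q^k$ in a modular form of weight $12k$. There is exactly one such form.

If $g\ge2$, then in all remaining cases both sides of (5.1) are pulled back from the case $n=0$. \qed

\hd{Lemma 16.} {\em Let $g\ge2$, and suppose that $F_0,\dots,F_{g-1}$ satisfy $(E_0),\dots,(E_{g-1})$. There is a section $B$ of $\LL$ on the divisor $(k+1)\Delta$ of $\Mb_g$ such that $(E_g)$ holds if and only if $F_g$ restricts to $B$.}

\pf Near a stable curve with $r$ nodes, $\Delta$ has the equation $t_1\cdots t_r=0$, where the $t_i$ are part of a coordinate system. When one node is cut, each connected component of the result has arithmetic genus less than $g$. So Lemma 14 gives a section $B_i$ on $\{t_i^{k+1}=0\}$. It does not depend on the order of $P$ and $Q$, since the bilinear form is symmetric.

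We compare $B_1$ and $B_2$ on $\{t_1^{k+1}=t_2^{k+1}=0\}$. Cut both nodes and sew them again, with parameters $q_1,q_2$. As in Lemma 14, the resulting map is faithfully flat modulo $(q_1^{k+1},q_2^{k+1})$. So it suffices to compare the pull-backs.

By definition, $B_1$ is given by $\sigma_1\bigl(\sum_hq_1^h\sum_{v\in\Vir_h}\la v\otimes v'\ra\bigr)$, on a curve which still has the second node. That node lies on a connected component of genus less than $g$, where the hypothesis applies with the insertions $v,v'$. Hence the pull-back of $B_1$ is
$$\sigma_1\sigma_2\Bigl(\sum_{h,l\le k}q_1^hq_2^l\sum_{v\in\Vir_h}\ \sum_{w\in\Vir_l}\la v\otimes v'\otimes w\otimes w'\ra\Bigr).$$
The same expression is obtained from $B_2$, because $\sigma_1$ and $\sigma_2$ commute.

Thus the $B_i$ agree in pairs. In a local trivialization, $B_i$ specifies the coefficients of those monomials in $t_1,\dots,t_r$ whose exponent in $t_i$ is at most $k$, and these specifications are consistent. So the $B_i$ define a unique section modulo $(t_1\cdots t_r)^{k+1}$. By uniqueness, the local sections are compatible with changes of chart, and they define $B$ on the stack. The last assertion follows from Lemmas 14 and 15. \qed

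\medskip

We write divisor classes additively, and let $\delta$ be the class of $\Delta$ on the stack.

\hd{Lemma 17.} {\em If $g\ge2$ and $k\ge2$, then $H^1\bigl(\Mb_g,\,12k\lambda-(k+1)\delta\bigr)=0$.}

\pf The canonical class of the stack is $\mathcal K=13\lambda-2\delta$ \cite{HM}. Hence
$$12k\lambda-(k+1)\delta=\mathcal K+H,\qquad H=(k-1)(11\lambda-\delta)+(k-2)\lambda.$$
By \cite{KV} there is a finite flat surjection $\pi:X\to\Mb_g$ with $X$ a smooth projective variety. The trace splits $\mathcal O\to\pi_*\mathcal O_X$, so by duality $\mathcal K$ is a direct summand of $\pi_*\mathcal K_X$. By the Kawamata--Viehweg vanishing theorem \cite[Theorem 4.3.1]{La}, it suffices to show that $H$ is nef and big on $X$.

Cornalba and Harris \cite[Theorem 1.3]{CH} proved the following for $b>0$. The class $a\lambda-b\delta$ is ample if $a>11b$. It has nonnegative degree on every complete curve not contained in $\Delta$ if $a\ge(8+4/g)b$.

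By the first statement, $11\lambda-\delta$ and $\lambda$ are nef. By the second, $10\lambda-\delta$ is nonnegative on every covering family of curves of $X$, so it is pseudo-effective \cite{BDPP}. Therefore
$$2(11\lambda-\delta)=(10\lambda-\delta)+(12\lambda-\delta)$$
is the sum of a pseudo-effective class and an ample class, and is big. It follows that $H$ is nef and big. \qed

\medskip

Theorem B is now a consequence of the last three lemmas.

\hd{Theorem 18.} {\em There is an extremal system of every level $k\ge1$. Let $k\ge2$ and $g\ge2$, and let $F_0,\dots,F_{g-1}$ satisfy $(E_0),\dots,(E_{g-1})$. Then the solutions $F_g$ of $(E_g)$ form a nonempty affine space over $H^0(\Mb_g,12k\lambda-(k+1)\delta)$.}

\pf For $k=1$, take the sections $F_g^{\mathbb V}$. Let $k\ge2$. By Lemma 17 the sequence
$$0\to H^0\bigl(\LL(-(k+1)\Delta)\bigr)\to H^0(\LL)\to H^0\bigl(\LL|_{(k+1)\Delta}\bigr)\to0$$
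is exact. By Lemma 16, the solutions of $(E_g)$ are the preimages of $B$. The induction starts with the sections $F_0,F_1$ of Lemma 15. \qed

\medskip

For $k=1$, the two parts of the paper together bear on the uniqueness conjecture of \cite{FLM}. The following statement removes the unitarity assumption and the auxiliary conjectures from the connection with slopes found in \cite{CC}.

\hd{Corollary 19.} {\em Let $W$ be holomorphic of central charge $24$, with $W_1=0$. Then either $W\cong\mathbb V$, or the class $12\lambda-2\delta$, of slope $6$, is effective on $\Mb_g$ for some $g\ge2$.}

\pf Both $(F_g^W)$ and $(F_g^{\mathbb V})$ are extremal systems of level $1$. If they coincide, then $W\cong\mathbb V$ by Lemma 13 and Corollary 10. Otherwise let $g$ be the least genus in which they differ. Then $g\ge2$ by Lemma 15, and by Lemma 16 the nonzero section $F_g^W-F_g^{\mathbb V}$ vanishes on $2\Delta$. \qed

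\hd{Remark.} (1). By Theorem 18, modular invariance and the factorization conditions $(E_g)$ cannot exclude an extremal algebra at any level or in any genus. The partition functions of an actual unitary algebra also satisfy positivity and rank conditions. We have not shown that these can be met.

(2). By Theorem 7 and Lemma 13, an extremal system belongs to at most one unitary algebra.

\end{document}
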